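\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\List}{List}
\DeclareMathOperator{\pr}{pr}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}

\title{Sublinear-Time Clustering Oracles for Arbitrary Graphs via PageRank}
\author{Claude}
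\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local graph clustering finds a low-conductance set near a seed node, and after a series of results in 2026 its cost is almost linear in the volume of that set. Two limitations remain. Different seeds return overlapping clusters, and a large cluster costs as much as reading the graph. Sublinear-time clustering oracles avoid both, but only for inputs that are promised to split into a few expanders.

We remove this promise. For every graph with $m$ edges, we give query access to one partition that cuts at most $\eps m$ edges in expectation and is a weak expander decomposition with spectral gap $\Omega(\eps^2/\log^3 m)$. The preprocessing and each label query take $\tO(\sqrt m/\eps^2)$ graph queries. Both the gap and the dependence on $m$ are optimal up to logarithmic factors. The partition gives a local clustering guarantee of the Andersen--Chung--Lang type for target sets of all volumes at once. It also yields a Cheeger-type approximation for balanced cuts in arbitrary graphs with $\sqrt m\poly(\log m/\phi)$ queries, where $\phi$ is the target conductance.

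For small clusters we give a second oracle. It needs no preprocessing and lists the entire cluster of a node with $O(k\log^2k)$ expected queries, where $k$ is the target volume. This bound depends on neither the conductance nor the size of the graph.
\end{abstract}

\section{Introduction}

Spielman and Teng~\cite{ST04} introduced local clustering as a means of partitioning a graph one piece at a time. Andersen, Chung, and Lang (ACL)~\cite{ACL07} reduced the task to approximating a PageRank vector, and their push method reaches accuracy $\theta$ in $O(1/(\alpha\theta))$ time, where $\alpha$ is the teleportation parameter. Wei and Yang~\cite{WY26} showed that the factor $1/\alpha$ can be avoided, at a cost of $\tO(1/\theta^2)$. The bound $\tO(1/(\sqrt\alpha\,\theta))$ followed~\cite{CWY26,Zho26}, and Li, Xu, Yang, and Zhou~\cite{LXYZ26} obtained $\theta^{-1-o(1)}$ in a model with idealized linear solves. One cluster of volume $k$ now costs about as much as writing it down.

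This does not give local access to a \emph{clustering}. The sets found from different seeds overlap, so they do not tell us whether two nodes belong together. Moreover, when $k$ is comparable to the number of edges $m$, the algorithms read a constant fraction of the graph.

Consistent answers have been obtained under structural assumptions. Spectral clustering oracles~\cite{Pen20,GKLMS21,KKW26} label a node in roughly square-root time, provided the graph is a union of a few expanders of comparable size. Partition oracles~\cite{HKNO09,LR15,KSS21} list the cluster of a node, and the polynomial bound of~\cite{KSS21} is for bounded-degree graphs that exclude a minor.

In this paper we show that neither kind of assumption is needed. Every graph can be clustered consistently, with a Cheeger-type guarantee, at a cost of about $\min\{k,\sqrt m\}$ queries per node.

\subsection{Problem Formulation}

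Let $G=(V,E)$ be a simple undirected graph with $n$ nodes, $m\ge10$ edges, and no isolated nodes. It need not be connected. We write $A$ for its adjacency matrix, $D$ for its degree matrix, $d(v)$ for the degree of $v$, and $N(v)$ for the neighbors of $v$. For $S\subseteq V$, let $\vol(S):=\sum_{v\in S}d(v)$, let $\cut(S)$ be the number of edges leaving $S$, and let $\phi(S):=\cut(S)/\vol(S)$. This is the conductance of $S$ when $\vol(S)\le m$. The \emph{energy} of $f\in\R^V$ is $\cE(f):=\sum_{uv\in E}(f(u)-f(v))^2$.

A \emph{graph query} returns the degree of a node or one of its neighbors. For our first oracle we also assume that $m$ is known and that a query may return a uniformly random edge. In bounded-degree graphs, random nodes can replace random edges. As usual for local computation algorithms~\cite{RTVX11}, all calls to an oracle share a read-only random tape. Running times count arithmetic operations.

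The PageRank vector of a source $s\in\R^V$ is the solution of $\pr_\alpha(s)=\alpha s+(1-\alpha)AD^{-1}\pr_\alpha(s)$. We abbreviate $p_v:=\pr_\alpha(e_v)$. A vector $\tilde p\ge0$ is an \emph{ACL $\theta$-approximation} of $p_v$ if $\tilde p=\pr_\alpha(e_v-r)$ for a \emph{residue} $r$ with $0\le r\le\theta d$. In that case $0\le p_v-\tilde p\le\theta d$.

\begin{fact}[\cite{WY26,ACL07}]\label{fact:acl}
The active-set method of~\cite{WY26}, run with exact linear solves, deterministically computes an ACL $\theta$-approximation with support volume at most $2/\theta$, together with its residue. It uses $O(1/\theta)$ graph queries and $\poly(1/\theta)$ time, for every $\alpha$. The push method deterministically computes an ACL $\theta$-approximation and its residue in $O(1/(\alpha\theta))$ time.
\end{fact}

A \emph{label oracle} first builds a table and then, given a node, returns a label that depends only on the node, the graph, the table, and the tape. Nodes with equal labels form the parts of a partition $\cP$, and $\cP(v)$ denotes the part of $v$. A good partition cuts few edges and has well-connected parts, in the following sense.

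\begin{definition}[$\lambda$-mixing partition]\label{def:mixing}
A partition $\cP$ is \emph{$\lambda$-mixing} if every $f\in\R^V$ satisfies
\[
\lambda\sum_{P\in\cP}\sum_{u\in P}d(u)\bigl(f(u)-f_P\bigr)^2\le\cE(f),
\qquad\text{where } f_P:=\frac{1}{\vol(P)}\sum_{u\in P}d(u)f(u).
\]
\end{definition}

This is the spectral form of a \emph{weak expander decomposition}. It holds if every part induces a subgraph of spectral gap $\lambda$, but it also allows a part to be held together by edges outside it. Taking $f=\one_S$ shows that the parts respect every sparse cut:
\begin{equation}\label{eq:respect}
\sum_{P\in\cP}\min\{\vol(P\cap S),\vol(P\setminus S)\}\le 2\cut(S)/\lambda\qquad\text{for all }S\subseteq V.
\end{equation}

\subsection{Our Results}

Our main result is a label oracle for all graphs. In its bounds, $\tO$ hides powers of $\log(m/\eps)$.

\begin{theorem}\label{thm:label}
Given $\eps\in(0,1)$ and $q\ge1$, there is a label oracle with the following properties on every graph $G$:
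\begin{itemize}
\item its partition cuts at most $\eps m$ edges in expectation;
\item with probability at least $1-m^{-2}$, its partition is $\lambda$-mixing, where $\lambda=\Theta(\eps^2/\log^3m)$;
\item its preprocessing makes $\tO(m/(q\eps^4))$ graph queries in expectation, and each label takes $O(q)$ graph queries.
\end{itemize}
For $q=\sqrt m/\eps^2$, both costs are $\tO(\sqrt m/\eps^2)$. Alternatively, the preprocessing and each label can be made to take $\tO(\sqrt m/\eps^3)$ expected time.
\end{theorem}

To our knowledge, no oracle with $o(m)$ queries was known to give an expander decomposition, even a weak one, for general graphs.

\paragraph{Remark (Optimality).}
The gap is optimal up to the logarithmic factor. On a long cycle, cutting $\eps m$ edges leaves an arc of length $\Omega(1/\eps)$ inside one part, and one period of a sine wave on this arc forces $\lambda=O(\eps^2)$.

The factor $\sqrt m$ is also necessary. Goldreich and Ron~\cite{GR02} proved that $\Omega(\sqrt n)$ queries are needed to distinguish a bounded-degree expander from a disjoint union of two expanders of equal size. Let $\eps$ be a small constant. In the first graph, two random nodes get the same label with probability at least $0.9$. In the second, they do so with probability at most $1/2+m^{-2}$, by~\eqref{eq:respect}.

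\paragraph{Consequence for local graph clustering.}
The one partition of Theorem~\ref{thm:label} serves all target sets, and the cost of a label does not grow with the volume of the target.

\begin{corollary}\label{cor:seed}
Let $S$ be any nonempty set with $\phi(S)\le\lambda/5$, and draw a seed $v\in S$ with probability proportional to its degree. With probability at least $3/4$, we have $\vol(\cP(v))\le4\vol(S)$ and $\phi(\cP(v))\le10\eps$.
\end{corollary}

\paragraph{Consequence for balanced cuts.}
We obtain a Cheeger-type approximation for balanced separators from a vanishing fraction of the graph.

\begin{corollary}\label{cor:balanced}
Fix $\beta>0$. Given $\phi\in(0,1)$, an algorithm with $\tO(\sqrt m/\phi^{3/2})$ expected graph queries does one of the following with probability at least $2/3$:
\begin{itemize}
\item it returns a membership oracle for a cut of conductance $O\bigl(\sqrt{\phi\log^3m}\bigr)$ with volume $\Omega(m)$ on both sides, which takes $\tO(\sqrt m/\phi)$ graph queries per node;
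\item it correctly reports that no cut of conductance at most $\phi$ has volume at least $\beta\vol(V)$ on both sides.
\end{itemize}
\end{corollary}

\paragraph{Consequence for planted clusters.}
If the graph does consist of expanders, the oracle recovers them, whatever their number and sizes.

\begin{corollary}\label{cor:planted}
Let $Q_1,\dots,Q_t$ partition $V$, with at most $\phi_{\rm out}m$ edges between different sets. Suppose that every $X\subseteq Q_i$ with $\vol(X)\le\vol(Q_i)/2$ has at least $\phi_{\rm in}\vol(X)$ edges to $Q_i\setminus X$. Then, up to renaming labels, the oracle misclassifies an expected $O(\eps/\phi_{\rm in}+\phi_{\rm out}/\lambda+m^{-2})$ fraction of the volume.
\end{corollary}

Our second result concerns small clusters. Here the oracle returns the cluster itself, and its cost is independent of $m$.

\begin{theorem}\label{thm:list}
Given an integer $k\ge2$, the graph and the tape determine a partition $\cP$ with the following properties:
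\begin{itemize}
\item every part is a single node or has volume at most $32k$;
\item for every nonempty $S$ with $\vol(S)\le k$, the expected number of cut edges with an endpoint in $S$ is at most $\sqrt{\phi(S)+1/k}\cdot\vol(S)\polylog k$;
\item for every node $v$, an algorithm without preprocessing lists $\cP(v)$, using $O(k\log^2k)$ graph queries and $\poly(k)$ time in expectation.
\end{itemize}
\end{theorem}

The query bound is nearly optimal. On a disjoint union of bounded-degree expanders of volume $k$, typical parts must have $\Omega(k)$ nodes. Thus consistency across all seeds costs only a polylogarithmic factor more queries than finding one cluster. If $G$ has some partition into pieces of volume at most $k$ that cuts $\phi m$ edges, then summing over those pieces shows that $\cP$ cuts at most $m\sqrt{\phi+1/k}\,\polylog k$ edges in expectation.

\section{Overview}

\paragraph{Clustering by correlated sampling.}
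Suppose each node $v$ draws a sample $h(v)$ from its PageRank distribution $p_v$, and all the draws are coupled through shared randomness. Two nodes then disagree with probability about $\|p_u-p_v\|_1$. An entropy argument shows that this distance is $O(\sqrt{\alpha\log m})$ on an average edge of \emph{any} graph, so grouping nodes by their samples cuts few edges. If we group by $O(\log m)$ independent samples, then the PageRank vectors within a group overlap substantially. This overlap gives the mixing property.

\paragraph{Sampling in sublinear time.}
In the standard coupling, every node $y$ has a random clock $T_y$, and $h(v)$ maximizes $p_v(y)/(d(y)T_y)$. The difficulty is that $p_v$ may be spread over the whole graph. However, a node with a tiny PageRank value can win only if its clock is very early, and few nodes have early clocks. We call these nodes \emph{landmarks}. They can be listed in advance by sampling edges.

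An ACL approximation from $v$ gives accurate scores for all other nodes. For a landmark, we correct the approximation with stored random walks that start at the landmark. Earlier clocks need more walks but are proportionally rarer, so every scale of cluster volume contributes equally to the size of the table.

\paragraph{Listing a cluster.}
To list a cluster by asking for the label of each candidate would square the cost. Instead, we let centers compete for nodes with scores that are Lipschitz in the PageRank vector of the node. Each center divides its surroundings into blocks on which these vectors are nearly constant. All nodes of a block then have essentially the same short list of competing centers, which any one of them can compute. Nodes whose PageRank vectors are too spread out are handled with a larger $\alpha$. Since Fact~\ref{fact:acl} has no dependence on $\alpha$ in its query bound, we can afford to try all scales.

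\section{Other Related Work}

\paragraph{Clustering oracles and testers.}
The closest work to Theorem~\ref{thm:label} is on spectral clustering oracles~\cite{Pen20,GKLMS21,KKW26,SZPH26}. These also store random walks from sampled nodes, and several trade preprocessing or space against query time. They assume an inner-conductance promise, and their total cost grows with the number of clusters. Under that promise they can be more accurate than Corollary~\ref{cor:planted}, and they do not need a polylogarithmic gap between $\phi_{\rm out}$ and $\phi_{\rm in}^2$. Testers for expansion and cluster structure~\cite{CS10,KS11,CPS15,CKKMP18,PS26} answer a yes/no question. Menand and Waingarten~\cite{MW26} give local access to a sparse cut in dense graphs. Global algorithms for expander decomposition~\cite{ST04,SW19} and its weak variant~\cite{FLL25} read the whole graph.

\paragraph{Partition oracles.}
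The closest work to Theorem~\ref{thm:list} is that of Kumar, Seshadhri, and Stolman~\cite{KSS21}, who turn truncated random walks into a partition oracle for bounded-degree minor-free graphs. Their query complexity is a polynomial of very high degree. The oracle of~\cite{HKNO09} applies to all bounded-degree hyperfinite graphs, at a cost at least exponential in the size of the pieces.

\paragraph{Tools.}
We use correlated sampling~\cite{Bro97,KT02}, the bidirectional PageRank estimator of Lofgren, Banerjee, and Goel~\cite{LBG15}, low-diameter partitions~\cite{Bar96,CKR04}, and exponentially shifted scores as in Miller, Peng, and Xu~\cite{MPX13}. Bounding the variation of a random-walk distribution by entropy is a known idea; see~\cite{BDKY15}. Lemma~\ref{lem:smooth} localizes it with the classical ground-state inequality.

\section{The Label Oracle}

This section proves Theorem~\ref{thm:label} and its corollaries.

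\paragraph{Notation.}
Let $L_\alpha:=D-(1-\alpha)A$, so that $g^\top L_\alpha g=\alpha\sum_ud(u)g(u)^2+(1-\alpha)\cE(g)$. An \emph{$\alpha$-walk} stops with probability $\alpha$ before each step and otherwise moves to a random neighbor. Its endpoint from $u$ has law $p_u$. Reversibility and conditioning on the first step give
\begin{equation}\label{eq:basic}
d(u)p_u(v)=d(v)p_v(u),\qquad p_u=\alpha e_u+\frac{1-\alpha}{d(u)}\sum_{v\in N(u)}p_v .
\end{equation}
On an eigenvector of $I-D^{-1}A$ with eigenvalue $t\ge0$, the averaging operator $f\mapsto(\langle p_u,f\rangle)_{u\in V}$ has eigenvalue $\alpha/(\alpha+(1-\alpha)t)\ge1-t/\alpha$. Hence
\begin{equation}\label{eq:var}
\sum_ud(u)\sum_yp_u(y)\bigl(f(u)-f(y)\bigr)^2\le\frac2\alpha\,\cE(f).
\end{equation}
For $f=\one_S$ this is the familiar escape bound
\begin{equation}\label{eq:escape}
\sum_{u\in S}d(u)\,p_u(V\setminus S)\le\cut(S)/\alpha .
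\end{equation}

\subsection{Algorithm Description}

Give each node $y$ an independent exponential clock $T_y$ of rate $d(y)$. The \emph{ideal score} of $y$ for $v$ and the \emph{ideal sample} of $v$ are
\[
s_v(y):=\frac{p_v(y)}{d(y)T_y},\qquad h(v):=\arg\max_ys_v(y).
\]
The variables $1/s_v(y)$ are independent exponentials of rates $p_v(y)$, so $h(v)$ has law $p_v$.

Algorithm~\ref{alg:sample} approximates $h$. It has an accuracy parameter $\gamma\in(0,1/2)$ and uses
\[
t_0:=\frac1{\gamma q},\qquad W(t):=\left\lceil\frac{3\ln(4m/\gamma)}{\gamma^2q\max\{t,\gamma/m\}}\right\rceil .
\]

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Correlated sampling from PageRank}\label{alg:sample}
\textbf{Preprocessing:}\;
run a Poisson process of rate $2m$ on $[0,t_0]$, and mark each arrival with a random endpoint of a random edge\;
call the marked nodes \emph{landmarks}, and let $T_y$ be the first arrival marked $y$\;
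from each landmark $y$, run $W(T_y)$ independent $\alpha$-walks; store their endpoints and the degrees of these nodes\;
for any other node $y$, let $T_y$ be $t_0$ plus an exponential of rate $d(y)$, read from the tape when needed\;
\textbf{Sample$(v)$:}\;
compute an ACL $(1/q)$-approximation $\tilde p$ of $p_v$ and its residue $r$\;
for a landmark $y$, let $\hat\nu(y)$ be the average of $r(z)/d(z)$ over its stored endpoints $z$; for other nodes let $\hat\nu(y):=0$\;
\Return a node $\hat h(v)$ maximizing $\hat s_v(y):=\bigl(\tilde p(y)/d(y)+\hat\nu(y)\bigr)/T_y$, breaking ties by index\;
\end{algorithm}

By Poisson thinning and memorylessness, the clocks generated by the algorithm have the required joint law. Only landmarks and nodes in the support of $\tilde p$ need to be examined in the last line.

The oracle runs $R$ independent copies of the algorithm with
\[
R:=\lceil4\ln(4m^4)\rceil,\qquad \alpha:=\frac{\eps^2}{(56R)^2\ln(4m)},\qquad\gamma:=\frac{\eps}{144R}.
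\]
The label of $v$ is the tuple of its $R$ samples. We set $\lambda:=\alpha/8$.

\subsection{Correctness Analysis}

The analysis rests on two lemmas, which are proved in the next two subsections. The first says that PageRank vectors vary slowly along edges. We state it in a general form for reuse in Section~\ref{sec:list}. For a vector $z$, let $\|z\|_{(M)}$ be the sum of its $M$ largest absolute entries.

\begin{lemma}\label{lem:smooth}
Let $\alpha\le1/2$, let $M\ge2$ be an integer, and let $U\subseteq V$. Let $(\mu_u)_{u\in V}$ be probability vectors on $V$ such that $\mu_u=\alpha e_u+\frac{1-\alpha}{d(u)}\sum_{v\in N(u)}\mu_v$ for all $u\in U$. Then every $g\in\R^V$ supported in $U$ satisfies
\[
\sum_ug(u)^2\sum_{v\in N(u)}\|\mu_u-\mu_v\|_{(M)}^2\le12\ln(2M)\cdot g^\top L_\alpha g .
\]
\end{lemma}

The second says that the algorithm rarely deviates from the ideal sample.

\begin{lemma}\label{lem:sample}
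For every node $v$, we have $\Pr[\hat h(v)\ne h(v)]\le9\gamma$. The expected number of walks in the preprocessing is $O\bigl(m\log^2(m/\gamma)/(\gamma^2q)\bigr)$.
\end{lemma}

We also need the standard estimate for correlated sampling:
\begin{equation}\label{eq:corr}
\tfrac12\|p_u-p_v\|_1\le\Pr[h(u)\ne h(v)]\le\|p_u-p_v\|_1 .
\end{equation}
The lower bound holds for every coupling. For the upper bound, let $a:=\min\{p_u,p_v\}$ and $b:=\max\{p_u,p_v\}$ entrywise. Both samples equal $y$ if $a(y)/(d(y)T_y)>b(z)/(d(z)T_z)$ for all $z\ne y$, which has probability at least $a(y)/\|b\|_1$. With $\tau:=\frac12\|p_u-p_v\|_1$, summing over $y$ gives agreement with probability at least $(1-\tau)/(1+\tau)\ge1-2\tau$.

We first bound the number of cut edges around any set.

\begin{lemma}\label{lem:cut}
For $S\subseteq V$, let $S^+:=\{u:p_u(S)\ge1/4\}$. Then $\vol(S^+)\le4\vol(S)$. Moreover, the expected number of pairs $(u,v)$ with $u\in S^+$, $v\in N(u)$, and $\cP(u)\ne\cP(v)$ is at most $\eps\vol(S)$.
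\end{lemma}

\begin{proof}
Let $g(u):=p_u(S)$. By~\eqref{eq:basic}, $\sum_ud(u)g(u)=\vol(S)$ and $L_\alpha g=\alpha D\one_S$. The first identity gives the volume bound, and the second gives $g^\top L_\alpha g\le\alpha\vol(S)$.

Apply Lemma~\ref{lem:smooth} with $U=V$, $\mu_u=p_u$, and $M=2m\ge n$. Since $g^2\ge1/16$ on $S^+$,
\[
\sum_{u\in S^+}\sum_{v\in N(u)}\|p_u-p_v\|_1^2\le192\,\alpha\ln(4m)\vol(S).
\]
This sum has at most $4\vol(S)$ terms. By Cauchy--Schwarz, the corresponding sum of distances is at most $28\sqrt{\alpha\ln(4m)}\vol(S)$. By~\eqref{eq:corr} and Lemma~\ref{lem:sample}, one copy separates $u$ from $v$ with probability at most $\|p_u-p_v\|_1+18\gamma$. The expected number of separated pairs is therefore at most
\[
R\bigl(28\sqrt{\alpha\ln(4m)}+72\gamma\bigr)\vol(S)=\eps\vol(S).\qedhere
\]
\end{proof}

Next we show that the parts mix.

\begin{lemma}\label{lem:mix}
With probability at least $1-m^{-2}$, all nodes $u,v$ in a common part satisfy $\|p_u-p_v\|_1\le1$. On this event, $\cP$ is $(\alpha/8)$-mixing.
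\end{lemma}

\begin{proof}
If $\|p_u-p_v\|_1>1$, then each copy independently separates $u$ from $v$ with probability at least $1/2-18\gamma\ge1/4$. They share a label with probability at most $(3/4)^R\le1/(4m^4)$. A union bound over at most $2m^2$ pairs proves the first claim.

Fix $f$, and let $a(u):=\sum_yp_u(y)(f(u)-f(y))^2$. If $u$ and $v$ lie in a common part, then $\sum_y\min\{p_u(y),p_v(y)\}\ge1/2$. Multiply the inequality
\[
(f(u)-f(v))^2\le2(f(u)-f(y))^2+2(f(v)-f(y))^2
\]
by $\min\{p_u(y),p_v(y)\}$ and sum over $y$. This gives $(f(u)-f(v))^2\le4(a(u)+a(v))$. Hence, for every part $P$,
\[
\sum_{u\in P}d(u)(f(u)-f_P)^2=\frac1{2\vol(P)}\sum_{u,v\in P}d(u)d(v)(f(u)-f(v))^2\le4\sum_{u\in P}d(u)a(u).
\]
Summing over the parts and using~\eqref{eq:var} gives the bound $8\cE(f)/\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:label}]
Lemma~\ref{lem:cut} with $S=V$ counts each cut edge twice and gives the first property. Lemma~\ref{lem:mix} gives the second.

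Each copy samples $2mt_0$ edges in expectation, and each walk has expected length at most $1/\alpha$. By Lemma~\ref{lem:sample}, the table has expected size $\tO(m/(q\eps^2))$ and costs $\tO(m/(q\eps^4))$ expected queries and time. A label needs one ACL approximation, shared by all copies, and one pass over the table. By Fact~\ref{fact:acl}, it takes $O(q)$ graph queries. If we use the push method instead, it takes $\tO(q/\eps^2+m/(q\eps^2))$ expected time. Choosing $q=\sqrt m/\eps$ gives the stated time bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:seed}]
By~\eqref{eq:escape}, the seed has $p_v(S)<3/4$ with probability at most $4\phi(S)/\alpha\le1/10$. If $p_v(S)\ge3/4$ and the event of Lemma~\ref{lem:mix} holds, then $\cP(v)\subseteq S^+$, which gives the volume bound. By Lemma~\ref{lem:cut},
\[
\E\bigl[\one\{\cP(v)\subseteq S^+\}\,\phi(\cP(v))\bigr]\le\frac1{\vol(S)}\,\E\sum_{P\in\cP,\;P\subseteq S^+}\cut(P)\le\eps .
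\]
By Markov's inequality, the total failure probability is at most $1/10+m^{-2}+1/10\le1/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:balanced}]
Choose $\eps$ so that $\lambda=4\phi$. If this requires $\eps\ge1$, use the partition into single nodes instead. Color the labels by independent fair bits from the tape, and let $X$ be the union of the parts of one color.

Suppose that some $S$ has $\phi(S)\le\phi$ and $\beta\vol(V)\le\vol(S)\le m$. If $\cP$ is $\lambda$-mixing, then~\eqref{eq:respect} shows that every part misses volume at least $\vol(S)/2$. Single nodes do so as well. In that case the product $\vol(X)\vol(V\setminus X)$ has expectation at least $\beta\vol(V)^2/8$ over the colors, and it never exceeds $\vol(V)^2/4$. So with probability at least $\beta/4$, both sides have volume at least $\beta\vol(V)/16$. Also, $\cut(X)\le16\eps m/\beta$ except with probability $\beta/16$. A trial therefore produces such a cut with probability at least $\beta/8$.

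Run $O(1/\beta)$ independent trials. For each, label the endpoints of $O_\beta(1+1/\eps)$ random edges. By Chernoff bounds, with probability $0.9$ these samples let us accept every cut that meets the two bounds above and reject every cut that misses one of them by a factor of $4$. Return an accepted cut if there is one, and otherwise report that no set $S$ exists.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planted}]
Consider the pieces $P\cap Q_i$. Within $Q_i$, every piece except a largest one has at most half the volume of $Q_i$. So the non-largest pieces of all the $Q_i$ have total volume at most $2/\phi_{\rm in}$ times the number of edges cut by $\cP$.

Next, sum Definition~\ref{def:mixing} over $f=\one_{Q_i}$ for all $i$. The right side totals at most $2\phi_{\rm out}m$, and a part $P$ contributes at least $\lambda(\vol(P)-\max_i\vol(P\cap Q_i))$ to the left side. So, when $\cP$ is $\lambda$-mixing, the non-largest pieces of all the parts have total volume at most $2\phi_{\rm out}m/\lambda$.

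Match $P$ with $Q_i$ when $P\cap Q_i$ is the chosen largest piece of both. This is a matching, and it classifies correctly every node not counted above.
\end{proof}

\subsection{Bounding the Variation Along Edges}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
We use a truncated entropy. For $x\in[0,1]$ let $\psi(x):=x\ln\frac{2}{x+1/M}$, and for a probability vector $\mu$ let $\Psi(\mu):=\sum_y\psi(\mu(y))$. Then $0<\Psi(\mu)\le\ln(2M)$ and $\psi''(x)\le-1/(x+1/M)$. Taylor's theorem gives
\[
B(\nu,\mu):=\Psi(\mu)+\langle\nabla\Psi(\mu),\nu-\mu\rangle-\Psi(\nu)\ge\sum_y\frac{(\nu(y)-\mu(y))^2}{2(\nu(y)+\mu(y)+1/M)} .
\]
On any $M$ coordinates the denominators sum to at most $6$. By Cauchy--Schwarz, $\|\nu-\mu\|_{(M)}^2\le6B(\nu,\mu)$.

Let $F(u):=\Psi(\mu_u)$. For $u\in U$, the vector $\mu_u$ is a convex combination of $e_u$ and the vectors $\mu_v$ with $v\in N(u)$. Average the definition of $B(\cdot,\mu_u)$ over this combination. The linear terms cancel, and the terms belonging to $e_u$ are nonnegative, so
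\begin{equation}\label{eq:super}
(L_\alpha F)(u)\ge(1-\alpha)\sum_{v\in N(u)}B(\mu_v,\mu_u)\ge\frac1{12}\sum_{v\in N(u)}\|\mu_u-\mu_v\|_{(M)}^2 .
\end{equation}
Since $F$ is positive, the AM--GM inequality on each edge gives
\[
\sum_u\frac{g(u)^2}{F(u)}(L_\alpha F)(u)
=\sum_ud(u)g(u)^2-(1-\alpha)\sum_{uv\in E}\Bigl(g(u)^2\frac{F(v)}{F(u)}+g(v)^2\frac{F(u)}{F(v)}\Bigr)\le g^\top L_\alpha g .
\]
Substituting~\eqref{eq:super} and $F\le\ln(2M)$ on the left proves the lemma.
\end{proof}

\subsection{Bounding the Error Introduced by Sampling}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
We have $p_v=\tilde p+\sum_zr(z)p_z$. By~\eqref{eq:basic},
\[
T_y\,s_v(y)=\frac{p_v(y)}{d(y)}=\frac{\tilde p(y)}{d(y)}+\nu(y),\qquad\text{where }\nu(y):=\sum_zp_y(z)\frac{r(z)}{d(z)}\in[0,1/q].
\]
We claim that, except with probability $3\gamma$,
\begin{equation}\label{eq:scores}
|\hat s_v(y)-s_v(y)|\le\gamma\bigl(1+s_v(y)\bigr)\qquad\text{for all }y .
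\end{equation}

The smallest clock has rate $2m$, so it is below $\gamma/m$ with probability at most $2\gamma$. Condition on clocks that are all at least $\gamma/m$. If $y$ is not a landmark, the error is $\nu(y)/T_y\le1/(qt_0)=\gamma$. If $y$ is a landmark, then $q\hat\nu(y)$ is an average of $W(T_y)$ independent variables in $[0,1]$. Its mean is at most $qT_y(1+s_v(y))$, and~\eqref{eq:scores} allows a deviation of $\gamma$ times this quantity. By the Chernoff bound, the failure probability for $y$ is at most
\[
2\exp\bigl(-\gamma^2W(T_y)\,qT_y/3\bigr)\le\gamma/(2m).
\]
A union bound over at most $2m$ nodes proves the claim.

Now let $s_1\ge s_2$ be the two largest ideal scores, and let $Z:=1/s_1$. Then $Z$ is a standard exponential. Given $Z$ and the winner, the gap $1/s_2-Z$ is exponential of rate at most $1$. So we may write $1/s_2\ge Z+X$, where $X$ is a standard exponential independent of $Z$.

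If~\eqref{eq:scores} holds and $\hat h(v)\ne h(v)$, then $s_1-s_2\le2\gamma(1+s_1)$. Consequently,
\[
\frac X{Z+X}\le1-\frac{s_2}{s_1}\le2\gamma(1+Z)\le2\gamma(1+Z+X).
\]
The ratio $X/(Z+X)$ is uniform on $[0,1]$ and independent of $Z+X$. This event thus has probability at most $2\gamma\,\E[1+Z+X]=6\gamma$, and the total is $9\gamma$.

Finally, $T_y$ has density at most $d(y)$. The expected number of walks is therefore at most $2m\int_0^{t_0}W(t)\,dt=O\bigl(m\log^2(m/\gamma)/(\gamma^2q)\bigr)$.
\end{proof}

\section{Listing Entire Clusters}\label{sec:list}

This section proves Theorem~\ref{thm:list}. Set
\[
\rho:=\frac1{8k},\qquad\eta:=\frac1{200\ln(32k)},\qquad J:=\lceil\log_2k\rceil,\qquad\alpha_j:=2^{j-J-1}\quad(0\le j\le J).
\]
We call $j$ a \emph{scale}. Different scales use independent randomness. Until the proof of the theorem, we fix one scale and write $\alpha$ for $\alpha_j$.

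Define the truncated vectors $\bar p_u:=(p_u-\rho d)_+$, and let
\[
\omega(u,c):=\sum_y\min\{\bar p_u(y),\bar p_c(y)\},\qquad\Delta(u,v):=\|\bar p_u-\bar p_v\|_1 .
\]
The \emph{overlap} $\omega$ is symmetric, and $|\omega(u,c)-\omega(v,c)|\le\Delta(u,v)\le\|p_u-p_v\|_1$. The support $H_c$ of $\bar p_c$ has volume at most $8k$. We have $\omega(u,c)\le p_u(H_c)$ and $\sum_ud(u)p_u(H_c)=\vol(H_c)$, so
\begin{equation}\label{eq:ball}
\vol\{u:\omega(u,c)>1/4\}\le32k .
\end{equation}

The first lemma describes what one node can learn about its surroundings. We call the result its \emph{view}.

\begin{lemma}\label{lem:view}
For each node $c$, with $O(k\log k)$ graph queries and $\poly(k)$ time, one can compute a set $U_c$, a random partition of $V$ into \emph{blocks}, and a function $\sigma_c:V\to[0,1]$ that is constant on each block. The set $U_c$ is not random. Outside $U_c$ and its neighbors, the blocks are single nodes and $\sigma_c=0$. Moreover:
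\begin{enumerate}
\item nodes $u,v$ in the same block satisfy $\|p_u-p_v\|_1\le\eta$;
\item $|\sigma_c(u)-\omega(u,c)|\le2\eta$ for all $u$, and $\omega(u,c)\le\eta$ for $u\notin U_c$;
\item if $\pi_c(u,v)$ is the probability that $u$ and $v$ lie in different blocks, then every $g$ supported in $U_c$ satisfies $\sum_ug(u)^2\sum_{v\in N(u)}\pi_c(u,v)^2\le\polylog(k)\cdot g^\top L_\alpha g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use primes for quantities with teleportation parameter $\alpha/2$. Let $\tilde p$ be the ACL $\theta$-approximation of $p'_c$ from Fact~\ref{fact:acl}, with $\theta:=\eta\rho/8$, and let $U=U_c$ be its support. Then $\vol(U)=O(k\log k)$. Let $p^U_u(y)$ be the probability that an $\alpha$-walk from $u$ ends at $y$ and visits only nodes of $U$. Reversibility gives $d(u)p^U_u(y)=d(y)p^U_y(u)$.

\emph{Overlaps are determined by $U$.} Let $x:=D^{-1}\tilde p$. On $U$ we have $L_{\alpha/2}\,x\le(\alpha/2)e_c$, and $D^{-1}p'^U_c$ satisfies the same relation with equality. Both vectors vanish outside $U$. Principal submatrices of $L_{\alpha/2}$ have nonnegative inverses, so $\tilde p\le p'^U_c$. Therefore $p'_c-p'^U_c\le\theta d$.

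Two consecutive $\alpha$-walks have total length $t$ with probability $(t+1)\alpha^2(1-\alpha)^t$. This is at most $4\cdot\frac\alpha2(1-\frac\alpha2)^t$, because $1-\alpha\le(1-\frac\alpha2)^2$ and $(t+1)(1-\frac\alpha2)^t\le2/\alpha$. Using $d\le p_c/\rho$ on $H_c$, we obtain for every $u$
\[
d(u)\,(p_u-p_u^U)(H_c)=\sum_{y\in H_c}d(y)(p_y-p_y^U)(u)\le\frac1\rho\sum_yp_c(y)(p_y-p^U_y)(u)\le\frac4\rho\,(p'_c-p'^U_c)(u).
\]
The last step holds because both sides count only walks from $c$ to $u$ that visit a node outside $U$. Hence $(p_u-p_u^U)(H_c)\le4\theta/\rho=\eta/2$ for all $u$, including $u=c$.

Define $\tilde\omega(u)$ like $\omega(u,c)$, with $p^U_u$ and $p^U_c$ in place of $p_u$ and $p_c$. Only $y\in H_c$ contribute to either sum, so $0\le\omega(u,c)-\tilde\omega(u)\le\eta$. Also, $\tilde\omega=0$ outside $U$.

\emph{Blocks.} Let $\mu_u$ be the law of the endpoint of an $\alpha$-walk from $u$ that is also stopped as soon as it is outside $U$. Continuing the stopped walks maps $\mu_u$ to $p_u$ by a stochastic matrix that does not depend on $u$. Thus $\|p_u-p_v\|_1\le\|\mu_u-\mu_v\|_1$. The vectors $\mu_u$ and $p^U_u$ can be computed by linear solves from the adjacency lists of $U$.

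Let $\bar U$ consist of $U$ and its neighbors. Any metric on $M$ points has an efficiently samplable partition into sets of diameter at most $\eta$ that separates two points with probability $O(\eta^{-1}\log M)$ times their distance~\cite{Bar96,CKR04}. Apply this to $\bar U$ with the distance $\|\mu_u-\mu_v\|_1$ to obtain the blocks. On each block, let $\sigma_c$ be the value of $\tilde\omega$ at the node of smallest index.

Properties (1) and (2) follow. For $u\in\bar U$, the vector $\mu_u$ is supported in $\bar U$. So Lemma~\ref{lem:smooth} with $M=\max\{|\bar U|,2\}$ gives property (3).
\end{proof}

The randomness of the view of $c$ is read from a segment of the tape reserved for $c$. Independently, each $c$ has a \emph{shift} $\xi_c:=\min\{1/4,\eta X_c\}$, where $X_c$ is a standard exponential. For $\sigma:V\to\R$ and $a\ge0$, define the list of near-winners
\[
\List_a(\sigma):=\Bigl\{c:\ \sigma(c)+\xi_c+a\ge\max\bigl\{2/3,\ \max_{c'}(\sigma(c')+\xi_{c'})\bigr\}\Bigr\}.
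\]
Directly from the definition,
\begin{equation}\label{eq:nest}
\|\sigma-\sigma'\|_\infty\le b\quad\Longrightarrow\quad\List_a(\sigma)\subseteq\List_{a+2b}(\sigma').
\end{equation}
Write $\Lambda(u):=\List_{14\eta}(\omega(u,\cdot))$. This list depends only on the shifts. The next lemma bounds its membership probabilities by a smooth partition of unity.

\begin{lemma}\label{lem:unity}
There are functions $\chi_c:V\to[0,1]$, with $\chi_c$ supported in $U_c$, such that for all $u$ and $v$
\[
\sum_c\chi_c(u)^2\le1,\qquad\Pr[c\in\Lambda(u)]=O\bigl(\chi_c(u)^2\bigr),\qquad\sum_c\bigl(\chi_c(u)-\chi_c(v)\bigr)^2\le\frac{16\Delta(u,v)^2}{\eta^2}.
\]
In particular, $\E|\Lambda(u)|=O(1)$.
\end{lemma}

\begin{proof}
Let $C_u:=\{c:\omega(u,c)>1/4\}$. By~\eqref{eq:ball} and symmetry, $|C_u|\le32k\le e^{1/(4\eta)}$. Put
\[
w_0:=e^{2/(3\eta)},\qquad w_c:=e^{\omega(u,c)/\eta},\qquad Z:=w_0+\sum_{c\in C_u}w_c,
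\]
and define
\[
b_c(u):=\bigl(e^{\omega(u,c)/(2\eta)}-e^{1/(8\eta)}\bigr)_+,\qquad\chi_c(u):=b_c(u)\Big/\sqrt{w_0+\textstyle\sum_{c'}b_{c'}(u)^2}.
\]
The first inequality is immediate. Since $\chi_c(u)=0$ unless $\omega(u,c)>1/4$, the support of $\chi_c$ lies in $U_c$.

\emph{Membership.} A node $c$ can belong to $\Lambda(u)$ only if $\omega(u,c)\ge2/3-1/4-14\eta\ge1/3$. For such $c$ we have $b_c(u)\ge\sqrt{w_c}/2$, so $\chi_c(u)^2\ge w_c/(4Z)$.

Let $M_c$ be the maximum of $2/3$ and of $\omega(u,c')+\xi_{c'}$ over $c'\ne c$, and let $Y:=e^{-M_c/\eta}$. Since $\Pr[\xi_c\ge x]\le e^{-x/\eta}$ for all $x$, we get $\Pr[c\in\Lambda(u)]\le e^{14}w_c\,\E Y$. We always have $Y\le1/w_0$. For $0<y<1/w_0$ and $c'\in C_u$,
\[
\Pr\bigl[\omega(u,c')+\xi_{c'}<\eta\ln(1/y)\bigr]\le\exp\bigl(-w_{c'}y+e^{-1/(4\eta)}\bigr),
\]
where the second term accounts for the truncation of the shift. Multiplying over $c'\in C_u\setminus\{c\}$ and using $w_0y<1$ gives $\Pr[Y>y]\le e^{2-y(Z-w_c)}$. Thus $\E Y\le e^2/(Z-w_c)$, and
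\[
\Pr[c\in\Lambda(u)]\le\min\Bigl\{1,\frac{e^{16}w_c}{Z-w_c}\Bigr\}\le\frac{2e^{16}w_c}{Z}=O\bigl(\chi_c(u)^2\bigr).
\]

\emph{Smoothness.} Write $\Delta=\Delta(u,v)$. The bound is trivial if $\Delta>\eta$. Otherwise,
\[
|b_c(u)-b_c(v)|\le\bigl(b_c(u)+e^{1/(8\eta)}\bigr)\Delta/\eta,
\]
and the left side is nonzero for at most $64k$ nodes $c$. Let $B(u)$ be the vector with entries $\sqrt{w_0}$ and $b_c(u)$ for $c\in V$. Since $128k\,e^{1/(4\eta)}\le4w_0$, we get $\|B(u)-B(v)\|_2\le2(\Delta/\eta)\|B(u)\|_2$. The normalizations of $B(u)$ and $B(v)$ therefore differ by at most $4\Delta/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
\emph{The partition.} At each scale, the \emph{owner} of $u$ is the node of smallest index in $\List_0(c\mapsto\sigma_c(u))$. If this list is empty, $u$ has no owner. The \emph{cell} of $u$ is the pair consisting of its owner $c$ and its block in the view of $c$, or the symbol $\bot$ if it has no owner. The \emph{level} of $u$ is the first scale at which it has an owner.

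Two nodes lie in the same part if they have the same level and the same cell at that level. Nodes that never have an owner form singleton parts. If $c$ owns $u$, then $\omega(u,c)\ge5/12-2\eta>1/4$, so~\eqref{eq:ball} gives the volume bound.

\emph{Listing a part.} Given $v$, go through the scales in increasing order. At each scale, compute the view of $v$, the list $\List_{10\eta}(\sigma_v)$, and the views of all members of that list. The list is computable because only nodes with $\sigma_v>0$ can affect it.

Suppose that $\|p_u-p_v\|_1\le\eta$ at this scale. By Lemma~\ref{lem:view}(2) and the symmetry of $\omega$, we have $|\sigma_c(u)-\sigma_v(c)|\le5\eta$ for every $c$. By~\eqref{eq:nest},
\[
\List_0\bigl(c\mapsto\sigma_c(u)\bigr)\subseteq\List_{10\eta}(\sigma_v)\subseteq\Lambda(v).
\]
So the computed views determine the cell of every such $u$, and in particular that of $v$.

Stop at the level $j$ of $v$, or return $\{v\}$ if there is none. Let $Q$ be the block in the cell of $v$. Every $u\in Q$ satisfies $\|p_u-p_v\|_1\le\eta$ at scale $j$, and the same holds at all earlier scales. Indeed, for $\alpha'<\alpha$, an $\alpha'$-walk is an $\alpha$-walk followed by a continuation that depends only on its endpoint, and such a continuation cannot increase $\ell_1$ distance. We can therefore compute the level and cell of every $u\in Q$ and output $\cP(v)\subseteq Q$ exactly.

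By Lemma~\ref{lem:unity}, we compute $O(1)$ views per scale in expectation. This gives $O(k\log^2k)$ expected graph queries and $\poly(k)$ expected time.

\emph{Cut edges at one scale.} Let $\kappa_j(u,v)$ be the probability that $u$ and $v$ have different cells at scale $j$. Suppose $\Delta(u,v)\le\eta$. By~\eqref{eq:nest}, the lists that define the owners of $u$ and $v$ are both contained in $\Lambda(u)$. If no member of $\Lambda(u)$ puts $u$ and $v$ in different blocks, then all members give them equal scores, and their cells coincide. The blocks are independent of the shifts, so for every pair
\[
\kappa_j(u,v)\le\frac{\Delta(u,v)}\eta+O(1)\sum_c\chi_c(u)^2\pi_c(u,v).
\]
Square this bound, apply Jensen's inequality, and use Lemma~\ref{lem:view}(3) with $g_c:=\one_S\chi_c$. With $K:=\sum_{u\in S}\sum_{v\in N(u)}\Delta(u,v)^2$, we get
\[
\sum_{u\in S}\sum_{v\in N(u)}\kappa_j(u,v)^2\le\polylog(k)\Bigl(K+\sum_cg_c^\top L_{\alpha_j}g_c\Bigr).
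\]
By Lemma~\ref{lem:unity}, $\sum_cg_c^\top L_{\alpha_j}g_c\le\alpha_j\vol(S)+\cut(S)+16K/\eta^2$. The vector $\bar p_u-\bar p_v$ has at most $16k$ nonzero entries, so $\Delta(u,v)\le\|p_u-p_v\|_{(16k)}$. Lemma~\ref{lem:smooth} with $g=\one_S$ then gives $K\le12\ln(32k)(\alpha_j\vol(S)+\cut(S))$. Altogether,
\begin{equation}\label{eq:onescale}
\sum_{u\in S}\sum_{v\in N(u)}\kappa_j(u,v)^2\le\polylog(k)\bigl(\alpha_j\vol(S)+\cut(S)\bigr).
\end{equation}

\emph{Summing over scales.} Let $S_{-1}:=S$, and let $S_j$ be the set of $u\in S$ with $p_u(V\setminus S)>1/8$ at scale $j$. By~\eqref{eq:escape}, $\vol(S_j)\le8\cut(S)/\alpha_j$. A node $u\in S\setminus S_j$ has $\omega(u,u)\ge p_u(S)-\rho\vol(S)\ge3/4$. Hence $\sigma_u(u)>2/3$, and $u$ always has an owner at scale $j$.

Suppose that an edge $uv$ with $u\in S$ is cut. If neither endpoint ever has an owner, then $u\in S_J$. Otherwise, let $j$ be the first scale at which one of them has an owner. Then $u\in S_{j-1}$, and the two cells differ at scale $j$. By Cauchy--Schwarz and~\eqref{eq:onescale}, the expected number of such edges is at most
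\[
\vol(S_J)+\polylog(k)\sum_{j=0}^J\sqrt{\vol(S_{j-1})\bigl(\alpha_j\vol(S)+\cut(S)\bigr)} .
\]
The first term is at most $16\cut(S)$. The summand for $j=0$ is at most $\vol(S)\sqrt{\phi(S)+1/k}$, since $\alpha_0\le1/k$. For $j\ge1$ we have $\vol(S_{j-1})\le\min\{\vol(S),16\cut(S)/\alpha_j\}$, so the summand is at most $\vol(S)\sqrt{17\phi(S)}$. This proves the theorem.
\end{proof}

\section{Concluding Remarks}

Our two oracles show that consistent clustering at target volume $k$ and conductance $\phi$ needs only
\[
\tO\bigl(\min\{k,\ \sqrt m/\phi\}\bigr)
\]
graph queries per node, with no assumption on the graph. We leave three questions open.

First, the parts in Theorem~\ref{thm:label} mix in $G$, but they need not induce expanders. We do not know how to obtain a strong expander decomposition with $o(m)$ queries.

Second, all our conductance guarantees have the square-root loss of Cheeger's inequality. This loss is unavoidable for the spectral guarantee of Definition~\ref{def:mixing}, but we have no evidence that it is necessary in Corollary~\ref{cor:balanced}.

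Third, we have not optimized running times. The time in Theorem~\ref{thm:list} is polynomial in $k$ rather than nearly linear, and we do not know the best dependence on $\eps$ in Theorem~\ref{thm:label}.

\end{document}
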